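\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ml}{\mathcal}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IT}{\mathbb T}
\newcommand{\IS}{\mathbb S}
\newcommand{\IK}{\mathbb K}
\newcommand{\IE}{\mathbb E}

\begin{document}

\title[Quasimodes on strongly perturbed tori]{Classification of the semiclassical measures of quasimodes on strongly perturbed tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
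We determine the semiclassical measures that quasimodes of width $c\hbar\eps$ of the operators $-\hbar^2\Delta/2+\eps^2V$, $\hbar\ll\eps\ll1$, can produce on the torus $\IT^d$. The classification holds for every $d\geq2$, every smooth $V$ and every $c\geq0$. It extends a theorem of Maci\`a and Rivi\`ere, who treated $d=2$ and $c=0$, and provides its converse. All the measures in the list occur as soon as $\eps\gg\sqrt\hbar$. Below this threshold there are arithmetic obstructions: for $\eps=\hbar^\alpha$ with $1/2<\alpha<1$ and generic $V$, at most $2\alpha/(2\alpha-1)$ closed geodesics carry mass, and this bound is sharp up to the endpoint.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the high-frequency analysis of an elliptic operator is to list the weak limits $\nu$ of the densities $|u|^2dx$ of its exact or approximate eigenfunctions. Complete lists are known in few cases. This article deals with the operators
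$$\hat P_\eps(\hbar):=-\frac{\hbar^2\Delta}2+\eps^2V\qquad\text{on }\IT^d:=\IR^d/\IZ^d,$$
where $d\geq2$, $V\in\ml C^\infty(\IT^d;\IR)$, $\hbar\to0^+$ along a sequence, and $\eps=\eps_\hbar>0$.

For eigenfunctions of the Laplacian, every $\nu$ is absolutely continuous. This follows from an inequality of Zygmund~\cite{Zy} when $d=2$ and is due to Bourgain in general, see~\cite{Ja}. Jakobson~\cite{Ja} proved that on $\IT^2$ the density is a trigonometric polynomial whose nonzero frequencies lie on at most two circles. Two-microlocal methods show that absolute continuity persists for accurate quasimodes when $\eps\leq\hbar$ \cite{Ma,AM,AFM}. We consider the regime of strong perturbations,
\begin{equation}\label{e:size}
\eps\to0\quad\text{and}\quad\hbar/\eps\to0,
\end{equation}
in which Wunsch found quasimodes concentrating on a closed geodesic \cite[Sect.~5.3]{AFM}. For $c\in[0,\infty)$, we call \emph{$c$-quasimode} a sequence $(u_\hbar)$ such that
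\begin{equation}\label{e:quasimode}
\|u_\hbar\|_{L^2}=1,\qquad\big\|(\hat P_\eps(\hbar)-\lambda_\hbar)u_\hbar\big\|_{L^2}\leq(c+o(1))\,\hbar\eps,
\end{equation}
for some real numbers $\lambda_\hbar\to1/2$. Its \emph{semiclassical measures} are the accumulation points of $a\mapsto\la u_\hbar,\Op^w_\hbar(a)u_\hbar\ra$. They are probability measures on $\IT^d\times\IS^{d-1}$, and their projections on $\IT^d$ are the limits $\nu$.

Maci\`a and Rivi\`ere \cite[Th.~1.1]{MR} proved that, for $d=2$ and $c=0$, the measure $\nu$ is the sum of an absolutely continuous part and of a part carried by closed geodesics that are critical for the averages of $V$. Related analyses of magnetic operators have since been carried out, also on $\IT^2$ \cite{LNS,Le}. The closest converse statements that we know concern perturbed harmonic oscillators. There, Arnaiz and Maci\`a~\cite{ArMa} realize measures carried by a single level set of the averaged perturbation, and they obtain a classification for small perturbations of the periodic oscillator in dimension two. For $\hat P_\eps(\hbar)$, we are not aware of an extension of the theorem of~\cite{MR} to $d\geq3$, nor of a description of the limits that actually occur, even for $d=2$.

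Our statements require some notation. A sublattice $\Lambda\subset\IZ^d$ with linear span $\la\Lambda\ra$ is \emph{primitive} if $\la\Lambda\ra\cap\IZ^d=\Lambda$. For a primitive $\Lambda\neq\IZ^d$, possibly $\{0\}$, set
$$V_\Lambda(x):=\sum_{k\in\Lambda}\hat V_ke^{2i\pi k\cdot x},\qquad p_\Lambda(x,\eta):=\frac{|\eta|^2}2+V_\Lambda(x).$$
The vector field $X_\Lambda:=\eta\cdot\partial_x-\nabla V_\Lambda\cdot\partial_\eta$ generates a complete flow $\varphi_\Lambda^t$ on
$$Z_\Lambda:=\IT^d_x\times\la\Lambda\ra_\eta\times(\IS^{d-1}\cap\Lambda^\perp)_\xi .$$
We measure the lack of invariance of a finite positive measure $\rho$ on $Z_\Lambda$ by
\begin{equation}\label{e:fisher}
I_\Lambda(\rho):=\sup\Big\{\int(X_\Lambda a-a^2)\,d\rho:\ a\in\ml C_c^\infty(Z_\Lambda;\IR)\Big\}.
\end{equation}
This is one quarter of the Fisher information of $\rho$ along the flow. It vanishes exactly when $\rho$ is invariant. Let $\ml M_c(V)$ be the set of probability measures of the form
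\begin{equation}\label{e:Mc}
\mu=\sum_{\Lambda\neq\IZ^d\ \text{primitive}}\ \int_{\la\Lambda\ra}\rho_\Lambda(\cdot,d\eta,\cdot),\qquad\text{with}\qquad\sum_\Lambda I_\Lambda(\rho_\Lambda)\leq c^2,
\end{equation}
where each $\rho_\Lambda$ is a positive measure on $Z_\Lambda$, invariant under the translations of $x$ by vectors of $\Lambda^\perp$. Our main result is the following.

\begin{theo}\label{t:main}
Let $d\geq2$, $V\in\ml C^\infty(\IT^d;\IR)$ and $c\in[0,\infty)$. Assume \eqref{e:size}.
\begin{enumerate}
\item Every semiclassical measure of a $c$-quasimode belongs to $\ml M_c(V)$.
\item If $\eps/\sqrt\hbar\to\infty$, every element of $\ml M_c(V)$ is the unique semiclassical measure of some $c$-quasimode.
\end{enumerate}
As $(\hbar,\eps)$ ranges over the sequences satisfying \eqref{e:size}, the set of semiclassical measures of $c$-quasimodes is therefore exactly $\ml M_c(V)$. This last assertion remains true if one imposes $\lambda_\hbar=1/2$.
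\end{theo}

For a primitive vector $v\in\IZ^d$, write $\Lambda_v:=v^\perp\cap\IZ^d$. A closed geodesic $\gamma$ of direction $v$ has length $|v|$ and carries a uniform probability measure $\delta_\gamma$. We call $\gamma$ \emph{critical} if $\nabla V_{\Lambda_v}=0$ on $\gamma$, and we set $V(\gamma):=\int V\,d\delta_\gamma$.

In the setting of \cite{MR}, namely $d=2$, $c=0$ and $\lambda_\hbar=1/2$, the list is explicit, because the ergodic invariant measures of $\varphi^t_\Lambda$ are carried by fixed points and periodic orbits. The limits $\nu$ are exactly the mixtures of the following probability measures:
\begin{itemize}
\item the Lebesgue measure;
\item the measures $\delta_\gamma$ with $\gamma$ critical;
\item the normalized densities $(\ml E-V_{\Lambda_v})^{-1/2}\mathbf 1_U$, where $\ml E\in\IR$ and $U$ is a connected component of $\{V_{\Lambda_v}<\ml E\}$ on which this function is integrable.
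\end{itemize}
The regularity statement of \cite{MR} itself extends to all dimensions and to the larger width $\ml O(\hbar\eps)$.

\begin{coro}\label{c:reg}
Assume \eqref{e:size}, and let $\nu$ be an accumulation point of $|u_\hbar|^2dx$ for a $c$-quasimode. Then $\nu=\nu_{\rm reg}+\nu_{\rm sing}$, where $\nu_{\rm reg}$ vanishes on the sets of zero two-dimensional Hausdorff measure and $\nu_{\rm sing}$ is a superposition of measures $\delta_\gamma$ with $\gamma$ critical. In particular, a closed geodesic $\gamma$ with $\nu(\gamma)>0$ is critical.
\end{coro}

Both results are sharp for each individual $\eps$ in the range \eqref{e:size}, in the following sense.

\begin{theo}\label{t:sharp}
Fix any sequence $(\hbar,\eps)$ satisfying \eqref{e:size}.
\begin{enumerate}
\item Every extreme point of the compact convex set $\ml M_0(V)$ is a semiclassical measure of a $0$-quasimode defined along a subsequence. In particular, $\nu=\delta_\gamma$ occurs for every critical $\gamma$.
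\item If $r_\hbar/(\hbar\eps)\to\infty$, then for every closed geodesic $\gamma$ there are normalized $u_\hbar$ and $\lambda_\hbar\to1/2$ such that $\|(\hat P_\eps(\hbar)-\lambda_\hbar)u_\hbar\|=o(r_\hbar)$ and every limit $\nu$ satisfies $\nu(\gamma)=1$.
\end{enumerate}
\end{theo}

One might then expect part (2) of Theorem~\ref{t:main} to hold in the whole range \eqref{e:size}. This is false.

\begin{theo}\label{t:arith}
Assume \eqref{e:size} and $\eps/\sqrt\hbar\to0$. Let $\nu$ be as in Corollary~\ref{c:reg}. For $1/2<\alpha<1$, set $N_\alpha:=2\alpha/(2\alpha-1)$.
\begin{enumerate}
\item If two closed geodesics $\gamma,\gamma'$ of commensurable lengths have positive $\nu$-mass, then $V(\gamma)=V(\gamma')$.
\item If $\eps=\ml O(\hbar^\alpha)$, the lengths of the closed geodesics of positive $\nu$-mass fall into at most $N_\alpha$ commensurability classes.
\item Let $\eps=\hbar^\alpha$ and $2\leq N<N_\alpha$. Let $\gamma_1,\dots,\gamma_N$ have pairwise incommensurable lengths, each maximizing $V(\gamma)$ among the closed geodesics parallel to it. Then every convex combination of the $\delta_{\gamma_j}$ is the limit of $|u_\hbar|^2dx$ for some $0$-quasimode.
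\end{enumerate}
\end{theo}

If $V$ is not constant, then some $V_{\Lambda_v}$ is not constant, and (1) forbids simultaneous concentration on a maximizing and a minimizing geodesic of direction $v$. The exponent $1/2$ in Theorem~\ref{t:main} is thus optimal for every nonconstant $V$. For generic $V$, distinct critical geodesics have distinct averages (Remark~\ref{r:generic}). If moreover $\eps=\hbar^\alpha$ and $N_\alpha\notin\IZ$, the largest number of closed geodesics that can carry mass is then exactly $\lfloor N_\alpha\rfloor$. For $\alpha>3/4$ this number is two, which recalls Jakobson's two circles.

We do not determine the full set of limits for a prescribed $\eps=\ml O(\sqrt\hbar)$, and we leave open the endpoint $N=N_\alpha$. Our existence statements concern quasimodes and not exact eigenfunctions.

\subsection*{Organization of the article}
Section~\ref{s:statements} introduces a two-microlocal measure that accounts for all resonances at once, and states the results about it. The theorems above are deduced from them in Section~\ref{s:deduction}, and the two-microlocal statements are proved in Section~\ref{s:proofs}. Appendix~\ref{a:measures} contains the purely classical arguments, including the proof of Corollary~\ref{c:reg}. Appendix~\ref{a:calculus} lists the semiclassical tools that we use.

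\section{Two-microlocal measures and their realization}\label{s:statements}

\subsection{Set-up and conventions}
We always assume \eqref{e:size}, and we usually omit the index $\hbar$. Set
$$h:=\hbar/\eps,\qquad H:=-\frac{h^2\Delta}2+V,\qquad E:=\lambda_\hbar/\eps^2 .$$
Then $h\to0$, and \eqref{e:quasimode} reads
\begin{equation}\label{e:qm}
\|u\|=1,\qquad\|(H-E)u\|\leq(c+o(1))h,\qquad\eps^2E\to1/2.
\end{equation}
We write $\Op$ for the Weyl quantization with parameter $h$, in the variables $(x,\eta)$, and $S$ for the space of symbols with bounded derivatives of all orders. The orthogonal projections of $\eta$ and of $D:=-i\nabla$ on $\la\Lambda\ra$ are denoted by $\eta_\Lambda$ and $D_\Lambda$. Scalar products are linear in the second variable.

\subsection{Two-microlocal measures}
In~\cite{AM}, resonances of higher rank are handled by successive second microlocalizations. We use instead a single compactification of momentum space, of a type familiar from Georgescu's approach to the $N$-body problem (see~\cite{AMN}). Let $\IK$ be the closure of the image of
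$$\IR^d\ni\eta\longmapsto(k\cdot\eta)_{k\in\IZ^d}\in(\IR\cup\{\infty\})^{\IZ^d}.$$
It is compact and metrizable. If $(\eta_n)$ converges in $\IK$, the $k$ for which $k\cdot\eta_n$ has a finite limit form a primitive lattice $\Lambda$, and $(\eta_n)_\Lambda$ converges in $\la\Lambda\ra$. These two data determine the limit in $\IK$. Hence $\IK$ is a countable disjoint union of Borel strata $\IK_\Lambda\simeq\la\Lambda\ra$.

Let $\ml A$ be the span of the functions $a(x,\eta_\Lambda,\xi)$, with $\Lambda$ primitive and $a\in\ml C_c^\infty(\IT^d\times\la\Lambda\ra\times\IR^d)$. Such a function extends continuously to $\IT^d\times\IK\times\IR^d$. Over $\IK_{\Lambda'}$, the extension is given by the same formula if $\Lambda\subset\Lambda'$, and it is zero otherwise. The space $\ml A$ is an algebra, dense in $\ml C_0(\IT^d\times\IK\times\IR^d)$ by the Stone--Weierstrass theorem. Set
$$\hat a:=\Op\big(a(x,\eta,\eps\eta)\big).$$
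For $a\in\ml A$, the symbol stays bounded in $S$. Let $u$ satisfy \eqref{e:qm}. By \eqref{e:garding}, along a subsequence there is a finite positive measure $\rho$ on $\IT^d\times\IK\times\IR^d$ such that
$$\la u,\hat au\ra\longrightarrow\int a\,d\rho\qquad\text{for all }a\in\ml A.$$
We call $\rho$ the \emph{two-microlocal measure} of $u$, and we denote by $\rho_\Lambda$ its restriction to $\IT^d\times\IK_\Lambda\times\IR^d$. Since $\hat a=\Op_\hbar^w(a)$ when $a$ does not depend on $\eta$, the $(x,\xi)$-marginal of $\rho$ is the semiclassical measure of $u$.

\subsection{Main results}
The first two statements are constraints on $\rho$.

\begin{theo}[Invariance]\label{t:inv}
The measure $\rho$ is a probability measure, and $\rho_{\IZ^d}=0$. Every other $\rho_\Lambda$ is carried by $Z_\Lambda$ and invariant under the translations by $\Lambda^\perp$. Moreover, $\sum_\Lambda I_\Lambda(\rho_\Lambda)\leq c^2$.
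\end{theo}

\begin{prop}[Energy localization]\label{p:level}
Suppose that $h/\eps\to\infty$, that $\Lambda=\Lambda_v$, and that $\rho_\Lambda\neq0$. Then $p_\Lambda$ equals a constant $\ml E$ almost everywhere for $\rho_\Lambda$, and there are integers $q=q_\hbar\geq0$ such that $E-2\pi^2h^2q^2/|v|^2\to\ml E$.
\end{prop}

The other statements are constructions. An \emph{arc} $\Gamma=(v,x_0,\eta_0,g)$ consists of a primitive vector $v$, a point $x_0\in\IT^d$, a nonzero vector $\eta_0\perp v$, and a function $g\in\ml C_c^\infty(\IR;\IR)$ with $\|g\|_{L^2}=1$. Let $z_t=(x_t,\eta_t)$ be the trajectory of $p_{\Lambda_v}$ issued from $(x_0,\eta_0)$. Define a probability measure $\rho^\Gamma$ on $Z_{\Lambda_v}$ by
$$\int a\,d\rho^\Gamma:=\int_\IR\int_0^1g(t)^2\,a\big(x_t+sv,\eta_t,v/|v|\big)\,ds\,dt,$$
and let $\mu^\Gamma$ be its $(x,\xi)$-marginal. The \emph{energy} of $\Gamma$ is $p_{\Lambda_v}(z_0)$, and its \emph{cost} is $c(\Gamma):=\|g'\|_{L^2}$.

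Quasimodes attached to different arcs can be added only if their values of $E$ agree up to $o(h)$. This is the main difficulty of the converse. We resolve it by showing that each arc is realized at almost every energy of the window
$$J:=\big\{\sigma^2/2:\ \eps^{-1}\leq\sigma\leq\eps^{-1}+\eps^{-1/2}\big\}.$$

\begin{theo}[Realization at most energies]\label{t:most}
Suppose that $h/\eps\to0$, and let $\Gamma$ be an arc. There are measurable sets $J^\Gamma\subset J$ with $|J^\Gamma|/|J|\to1$ such that, for every choice of $E=E_\hbar\in J^\Gamma$, some solution of \eqref{e:qm} with $c=c(\Gamma)$ has two-microlocal measure $\rho^\Gamma$, without extraction of a subsequence.
\end{theo}

\begin{prop}\label{p:some}
Let $\Gamma$ be an arc, $a\in\ml C_c^\infty(T^*\IT^d;\IR)$ and $R>0$. Under \eqref{e:size} alone, there are normalized $u$ and real $E$ with $\eps^2E\to1/2$ such that
$$\limsup_{\hbar\to0}\Big(\la u,\Op_\hbar^w(a)u\ra+Rh^{-2}\|(H-E)u\|^2\Big)\leq\int a\,d\mu^\Gamma+R\,c(\Gamma)^2.$$
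\end{prop}

\begin{prop}\label{p:max}
Suppose that $h/\eps\to\infty$. Let $\gamma$ be a closed geodesic of direction $v$ on which $V_{\Lambda_v}$ is maximal. Let $\sigma\in2\pi h|v|\IZ$ satisfy $\eps\sigma\to1$, and let $h\ll\varsigma\ll1$. Then there is a $0$-quasimode with $E=\sigma^2/2+V(\gamma)+\varsigma$ and $|u|^2dx\to\delta_\gamma$.
\end{prop}

\section{From the two-microlocal statements to Theorems \ref{t:main}, \ref{t:sharp} and \ref{t:arith}}\label{s:deduction}

\subsection{Proof of Theorem~\ref{t:main}}
Part (1) follows from Theorem~\ref{t:inv}. The hypothesis of part (2) means that $h/\eps=\hbar/\eps^2\to0$.

Consider first a finite convex combination $\sum\beta_j\mu^{\Gamma_j}$, where the arcs have pairwise distinct energies. For small $\hbar$, the sets $J^{\Gamma_j}$ have a common point $E$. Let $u_j$ be the quasimodes given by Theorem~\ref{t:most} for this $E$. Averaging over signs shows that, for some choice of signs, $u:=\sum\pm\sqrt{\beta_j}\,u_j$ satisfies
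$$\|(H-E)u\|^2\leq\sum\beta_j\|(H-E)u_j\|^2\leq h^2\Big(\sum\beta_jc(\Gamma_j)^2+o(1)\Big).$$
The measures $\rho^{\Gamma_j}$ have disjoint compact supports. Given $i\neq j$ and $r>0$, there is thus a real $b\in\ml A$ with $\|(1-\hat b)u_i\|+\|\hat bu_j\|\leq r+o(1)$. Since $[\hat a,\hat b]=\ml O(h)$ and $r$ is arbitrary, $\la u_i,\hat au_j\ra\to0$ for $a\in\ml A$ and for $a=1$. Hence $\|u\|\to1$, and the semiclassical measure of $u$ is $\sum\beta_j\mu^{\Gamma_j}$.

By Lemma~\ref{l:approx}, any $\mu\in\ml M_c(V)$ is the limit of a sequence $(\mu_n)$ of such combinations with $\limsup\sum\beta_jc(\Gamma_j)^2\leq c^2$. Letting $n=n(\hbar)$ tend to infinity slowly proves (2).

Finally, dividing both $\hbar$ and $\eps$ by $\sqrt{2\lambda_\hbar}$ divides $\hat P_\eps(\hbar)$ by $2\lambda_\hbar$. This turns $\lambda_\hbar$ into $1/2$ and preserves \eqref{e:size}, the constant $c$ and the semiclassical measure. \qed

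\subsection{Proof of Theorem~\ref{t:sharp}}
The set $\ml M_0(V)$ is convex. It is closed by Theorem~\ref{t:main} and a diagonal argument. Let $\ml L\subset\ml M_0(V)$ be the set of semiclassical measures of $0$-quasimodes along subsequences of the given $(\hbar,\eps)$. It is closed for the same reason.

Fix $\mu\in\ml M_0(V)$ and a real $a\in\ml C_c^\infty(T^*\IT^d)$. For each $n$, Lemma~\ref{l:approx} gives a convex combination of arcs, and therefore one arc $\Gamma$, with
$$\int a\,d\mu^\Gamma+n\,c(\Gamma)^2\leq\int a\,d\mu+\frac1n.$$
Proposition~\ref{p:some} with $R=n$ then yields an $\ml O(n^{-1/2})$-quasimode with $\limsup\la u,\Op^w_\hbar(a)u\ra\leq\int a\,d\mu+1/n$. Letting $n\to\infty$ slowly, we find $\mu'\in\ml L$ with $\int a\,d\mu'\leq\int a\,d\mu$. By the Hahn--Banach theorem, $\ml M_0(V)$ is the closed convex hull of $\ml L$. By Milman's converse to the Krein--Milman theorem, its extreme points lie in $\ml L$. If $\gamma$ is critical with direction $v$, then $\delta_\gamma\otimes\delta_{v/|v|}$ belongs to $\ml M_0(V)$. It is extreme because it is ergodic for the geodesic flow, which preserves all the elements of $\ml M_0(V)$. This proves (1).

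For (2), choose $a\geq0$ whose restriction to $\{|\xi|=1\}$ is a function $a_0(x)$ vanishing exactly on $\gamma$. Take an arc with the direction of $\gamma$ and with $x_0\in\gamma$. If $g$ is supported close enough to $0$, and $R$ is then taken small enough, the right-hand side in Proposition~\ref{p:some} is at most $1/n$. We obtain a $c_n$-quasimode, for some finite $c_n$, with $\limsup\int a_0|u|^2dx\leq1/n$. Since $c_n\hbar\eps=o(r_\hbar)$ for each $n$, it remains to let $n\to\infty$ slowly. \qed

\subsection{Proof of Theorem~\ref{t:arith}}
We use two theorems of Schmidt~\cite{Sc}. Let $\theta\in\IR^n$ have algebraic coordinates, with $1,\theta_1,\dots,\theta_n$ linearly independent over $\IQ$. For every $\kappa>0$, there is $c_\kappa>0$ such that, for all integers $q\geq1$ and all $k\in\IZ^n\setminus\{0\}$,
\begin{equation}\label{e:schmidt}
\operatorname{dist}(q\theta,\IZ^n)\geq c_\kappa q^{-1/n-\kappa},\qquad\operatorname{dist}(k\cdot\theta,\IZ)\geq c_\kappa|k|^{-n-\kappa}.
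\end{equation}
Pairwise incommensurable lengths $L_1,\dots,L_N$ of closed geodesics are square roots of integers with distinct squarefree parts. They are thus linearly independent over $\IQ$, and so are their inverses. Hence \eqref{e:schmidt} applies, with $n=N-1$, to $(L_j/L_1)_{j\geq2}$ and to $(L_1/L_j)_{j\geq2}$.

Let $\gamma_1,\dots,\gamma_N$ have positive $\nu$-mass, directions $v_j$ and lengths $L_j$. By the proof of Corollary~\ref{c:reg}, $\rho_{\Lambda_{v_j}}$ gives positive mass to $\{x\in\gamma_j,\ \eta=0\}$. Proposition~\ref{p:level} provides integers $q_j$ with $E-2\pi^2h^2q_j^2/L_j^2\to V(\gamma_j)$. It follows that $q_j\sim L_j/(2\pi\hbar)$ and
$$q_j-q_1L_j/L_1=\ml O(\hbar/h^2)=\ml O(\eps^2/\hbar)=o(1).$$
If $L_j/L_1\in\IQ$, the left-hand side lies in a discrete set, so it vanishes for small $\hbar$. Then $V(\gamma_j)=V(\gamma_1)$, which is (1). If the lengths are pairwise incommensurable, $N\geq2$ and $\eps=\ml O(\hbar^\alpha)$, the left-hand side is $\ml O(q_1^{1-2\alpha})$. The first inequality in \eqref{e:schmidt} gives $2\alpha-1\leq1/(N-1)$, which is (2).

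For (3), let $\theta=(L_1/L_j)_{j\geq2}$ and $0<\kappa<1$. By the second inequality in \eqref{e:schmidt}, the numbers $k\cdot\theta$ with $|k|\leq M$ are separated modulo $1$ by a constant multiple of $M^{-n-\kappa/2}$. Hence
$$\sum_{0<|k|\leq M}\operatorname{dist}(k\cdot\theta,\IZ)^{-1}=\ml O(M^{n+\kappa}).$$
Any ball of small radius $r$ in $\IT^n$ supports a function $\phi$ of integral $1$ with $|\hat\phi_k|\leq C(1+r|k|)^{-n-2}$. Expanding $\phi$ in Fourier series and summing over dyadic ranges of $|k|$, we get $\sum_{q\in Q}\phi(q\theta)=\#Q+\ml O(r^{-n-\kappa})$ for every interval of integers $Q$. The ball therefore contains a point $q\theta$, $q\in Q$, as soon as $\#Q\geq C'r^{-n-\kappa}$.

Take $r=\hbar^{2\alpha-1+\kappa}=o(\eps/h)$. Since $n(2\alpha-1)<1$, we have $r^{-n-\kappa}=o(1/\hbar)$ if $\kappa$ is small. We thus find integers $q_j$ with
$$q_1\sim\frac1{2\pi L_1\hbar},\qquad L_jq_j-L_1q_1=\frac\eps{2\pi h}\big(V(\gamma_1)-V(\gamma_j)+o(1)\big).$$
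The numbers $\sigma_j:=2\pi hL_jq_j$ satisfy $\eps\sigma_j\to1$, and the quantities $\sigma_j^2/2+V(\gamma_j)$ differ from each other by $o(1)$. We can then choose $E$ such that $h\ll E-\sigma_j^2/2-V(\gamma_j)\ll1$ for all $j$. Proposition~\ref{p:max} gives $0$-quasimodes $u_j$ with this common $E$. Their limits $\delta_{\gamma_j}$ are mutually singular, so $\int|u_i||u_j|\,dx\to0$ for $i\neq j$. After normalization, $\sum\sqrt{\beta_j}\,u_j$ is a $0$-quasimode with limit $\sum\beta_j\delta_{\gamma_j}$. \qed

\begin{rema}\label{r:generic}
For $V$ in a residual subset of $\ml C^\infty(\IT^d;\IR)$, distinct critical geodesics have distinct averages. Indeed, for each $v$, it is an open and dense condition that $V_{\Lambda_v}$ be a Morse function on $\IT^d/\IR v$ with distinct critical values. Suppose that this holds for $v$ and for $v'\neq\pm v$, and pick $k\in\Lambda_v\setminus\Lambda_{v'}$. For a suitable phase $\theta$, adding $t\cos(2\pi k\cdot x+\theta)$ to $V$ moves each critical value of $V_{\Lambda_v}$ at nonzero speed, and it does not change $V_{\Lambda_{v'}}$. So the two sets of critical values are disjoint for an open and dense set of potentials.
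\end{rema}

\section{Proof of the two-microlocal statements}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:inv}}
Since $(-\hbar^2\Delta-1)u\to0$, the measure $\rho$ is a probability measure carried by $\{|\xi|=1\}$. For compactly supported cutoffs $\chi$ and $\tilde\chi$, the symbol $\chi(k\cdot\eta)\tilde\chi(\xi)(k\cdot\xi)^2$ is $\ml O(\eps^2)$ on $\{\xi=\eps\eta\}$. Hence $k\cdot\xi=0$ almost everywhere for $\rho_\Lambda$, for every $k\in\Lambda$. So $\rho_{\IZ^d}=0$, and the other $\rho_\Lambda$ are carried by $Z_\Lambda$.

For the symbols used below, \eqref{e:calculus} gives
\begin{equation}\label{e:comm}
\tfrac ih[H,\hat a]=\big(\eta\cdot\partial_xa-\nabla V\cdot\partial_\eta a\big)^{\wedge}+\ml O(h+\eps).
\end{equation}
Fix a smooth $\vartheta:\IR\to[0,1]$ which vanishes near $0$ and equals $1$ outside $[-1,1]$.

To prove translation invariance, we divide by $k\cdot\eta$, as in~\cite{MR}. Let $k\neq0$, let $b\in\ml A$ be independent of $x$, and set
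$$a:=e^{2i\pi k\cdot x}\,b\;\frac{\vartheta(k\cdot\eta/R)}{2i\pi k\cdot\eta}.$$
This symbol is $\ml O(1/R)$ together with all its derivatives. By \eqref{e:qm}, $\la u,\frac ih[H,\hat a]u\ra=\ml O(1/R)$. Letting $\hbar\to0$ in \eqref{e:comm}, we get
$$\int e^{2i\pi k\cdot x}\,b\,\vartheta(k\cdot\eta/R)\,d\rho=\ml O(1/R).$$
As $R\to\infty$, $\vartheta(k\cdot\eta/R)$ tends to the indicator function of the union of the strata $\IK_\Lambda$ with $k\notin\Lambda$. Since $b$ is arbitrary, the $k$-th Fourier coefficient in $x$ of $\rho_\Lambda$ vanishes whenever $k\notin\Lambda$. This is the invariance under $\Lambda^\perp$.

Now take real functions $a_\Lambda\in\ml C_c^\infty(Z_\Lambda)$ for finitely many $\Lambda$. We must show that
\begin{equation}\label{e:goal}
\sum_\Lambda\int(X_\Lambda a_\Lambda-a_\Lambda^2)\,d\rho_\Lambda\leq c^2.
\end{equation}
Averaging $a_\Lambda$ over the translations by $\Lambda^\perp$ does not decrease the left-hand side. We may thus assume that $a_\Lambda$ is invariant under them, and we extend it in $\xi$ to an invariant element of $\ml C_c^\infty(\IT^d\times\la\Lambda\ra\times\IR^d)$. Set
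$$a:=\sum_\Lambda a_\Lambda(x,\eta_\Lambda,\xi)\,\vartheta_\Lambda(\eta)\in\ml A,\qquad\vartheta_\Lambda(\eta):=\prod_{k\notin\Lambda,\ |k|\leq N}\vartheta(k\cdot\eta/R).$$
By \eqref{e:qm},
$$\la u,\tfrac ih[H,\hat a]u\ra\leq2(c+o(1))\|\hat au\|\leq c^2+\|\hat au\|^2+o(1).$$
We have $\eta\cdot\partial_xa_\Lambda=\eta_\Lambda\cdot\partial_xa_\Lambda\in\ml A$. Hence \eqref{e:comm} gives, as $\hbar\to0$,
$$\int\Big(\sum_\Lambda\big(\eta_\Lambda\cdot\partial_xa_\Lambda-\nabla V\cdot\partial_\eta a_\Lambda\big)\vartheta_\Lambda-a^2\Big)d\rho\leq c^2+\ml O_N(1/R).$$
Let $R\to\infty$ and then $N\to\infty$. On $\IK_{\Lambda'}$, the function $\vartheta_\Lambda$ tends to $1$ if $\Lambda'\subset\Lambda$ and to $0$ otherwise, while $a_\Lambda$ and its derivatives vanish unless $\Lambda\subset\Lambda'$. Only $\Lambda'=\Lambda$ survives. Finally, $V$ may be replaced by $V_\Lambda$ in the integral against $\rho_\Lambda$, by translation invariance. This proves \eqref{e:goal}. \qed

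\subsection{Proof of Proposition~\ref{p:level}}
The argument rests on the separation of spectral clusters, as does its counterpart in~\cite{ArMa}. Write $H=H'+H''+(V-V_\Lambda)$, with the commuting operators
$$H':=\tfrac12|hD_\Lambda|^2+V_\Lambda,\qquad H'':=\tfrac12(v\cdot hD)^2/|v|^2.$$
The eigenvalues of $H''$ are the numbers $2\pi^2h^2q^2/|v|^2$, with $q\geq0$ an integer. Near $E$, their gaps are of order $h/\eps\to\infty$. Let $E-\ml E_\hbar$ be an eigenvalue closest to $E$, with index $q$ and eigenprojector $\Pi$.

For a real $\chi\in\ml C_c^\infty(\la\Lambda\ra)$, the function $w:=\chi(hD_\Lambda)u$ satisfies $(H-E)w=\ml O(h)$, and so $(H''-E)w=\ml O(1)$. Hence $(1-\Pi)w\to0$, and $H'(1-\Pi)w\to0$ because of the cutoff. The operator $\Pi(V-V_\Lambda)\Pi$ only involves the coefficients $\hat V_k$ with $|k\cdot v|=2q$. As $q\to\infty$, its norm tends to $0$. Applying $\Pi$ to the equation of $w$, we obtain $(H'-\ml E_\hbar)w\to0$.

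On the other hand, $\rho_{\IZ^d}=0$ implies that
$$\|w\|^2\to\int\chi^2d\rho_\Lambda,\qquad\|(H'-\ml E)w\|^2\to\int(p_\Lambda-\ml E)^2\chi^2d\rho_\Lambda\quad\text{for all }\ml E\in\IR.$$
Since $\rho_\Lambda\neq0$ and $\chi$ is arbitrary, $(\ml E_\hbar)$ is bounded, and $p_\Lambda=\ml E$ almost everywhere for each of its accumulation points $\ml E$. In particular, $(\ml E_\hbar)$ converges. \qed

\subsection{Averaging along a closed geodesic}\label{ss:averaging}
We now fix a primitive vector $v$ and set $L:=|v|$, $\omega:=v/L$ and $\Lambda:=\Lambda_v$. We regard $\varphi_\Lambda^t$ as the Hamiltonian flow of $p_\Lambda$ on the whole of $T^*\IT^d$. We need two steps of the averaging method, see~\cite{We}. Dividing Fourier coefficients by $2i\pi\omega\cdot k$, we find real $W,W_2\in\ml C^\infty(\IT^d)$ with
$$\omega\cdot\nabla W=V-V_\Lambda,\qquad\omega\cdot\nabla W_2=W.$$
Let $\sigma\in2\pi hL\IZ$ with $1/2\leq\eps\sigma\leq2$. All estimates below are uniform in $\sigma$ and locally uniform in $t$. Multiplication by
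$$G_\sigma:=\exp\Big(\frac ih\big(\sigma\,\omega\cdot x-\sigma^{-1}W\big)\Big)$$
is unitary on $L^2(\IT^d)$. A direct computation gives $G_\sigma^*HG_\sigma=\sigma^2/2+H_\sigma$, where
\begin{equation}\label{e:psigma}
H_\sigma=\Op(p_\sigma),\qquad p_\sigma:=\sigma\,\omega\cdot\eta+p_\Lambda-\sigma^{-1}\eta\cdot\nabla W+\tfrac12\sigma^{-2}|\nabla W|^2.
\end{equation}
For $a$ bounded in $S$, we have $[W,\Op(a)]=\ml O(h)$, and therefore
\begin{equation}\label{e:conj}
G_\sigma^*\Op(a)G_\sigma=\Op\big(a(x,\eta+\sigma\omega)\big)+\ml O(\eps).
\end{equation}
Let $U_\sigma(t):=e^{-itH_\sigma/h}$. Let $\Phi_\sigma^t$ be the flow of $\sigma\omega\cdot\eta+p_\Lambda$, that is, $\varphi_\Lambda^t$ followed by the translation by $\sigma t\omega$.

\begin{lemm}\label{l:egorov}
For $a$ in a bounded subset of $\ml C_c^\infty(T^*\IT^d)$,
$$U_\sigma(-t)\Op(a)U_\sigma(t)=\Op(a\circ\Phi_\sigma^t)+\ml O(h+\eps).$$
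If $\omega\cdot\partial_xa=0$, then $a\circ\Phi^t_\sigma=a\circ\varphi^t_\Lambda$ and the remainder is $\ml O(h+\eps^2)$.
\end{lemm}

\begin{proof}
The term $\sigma\omega\cdot\eta$ produces no remainder in the commutator formula. For a family $(b_t)$ that is smooth in $t$ and bounded in $\ml C_c^\infty$, we thus have
\begin{equation}\label{e:duhamel}
\frac d{dr}\,U_\sigma(-r)\Op(b_{t-r})U_\sigma(r)=U_\sigma(-r)\Op\big((\{p_\sigma,b\}-\partial_tb)_{t-r}\big)U_\sigma(r)+\ml O(h).
\end{equation}
For $b_t=a_t:=a\circ\Phi_\sigma^t$, the symbol on the right is $\ml O(\eps)$ in $\ml C_c^\infty$. If $\omega\cdot\partial_xa=0$, take instead $b_t=a_t+\sigma^{-2}\{\eta\cdot\nabla W_2,a_t\}$. The bracket of $\sigma\omega\cdot\eta$ with the corrector is $\sigma^{-1}\{\eta\cdot\nabla W,a_t\}$. It cancels the term of order $\eps$, and the symbol on the right becomes $\ml O(\eps^2)$. It remains to integrate in $r$.
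\end{proof}

\subsection{Wave packets and their time averages}
Fix an arc $\Gamma=(v,x_0,\eta_0,g)$, with energy $\ml E$. Near the closed geodesic through $x_0$, write $x=x_0+s\omega+y$ with $y\perp\omega$. The hypersurface $\ml Y:=\{\eta_0\cdot y=0\}$ is transverse to the flow $\varphi_\Lambda^t$ along the circle $\{(x_0+s\omega,\eta_0)\}$. There are thus a neighborhood $\ml U$ of this circle and a real $\ml T\in\ml C_c^\infty(T^*\IT^d)$, both invariant under translations along $\omega$, such that
$$\{p_\Lambda,\ml T\}=1\ \text{on }\ml U,\qquad\ml T=0\ \text{on }\ml U\cap\ml Y.$$
Choose $\chi_0,\chi_1\in\ml C_c^\infty(\ml U)$, supported close to $z_0$, with $\chi_0=1$ near $z_0$ and $\chi_1=1$ near $\supp\chi_0$. Let $\Psi_\sigma^t$ be the flow of $p_\sigma$. Its generator is the sum of the constant field $\sigma\omega\cdot\partial_x$ and of a field whose derivatives of all orders are $\ml O(1+|\eta|)$. So the derivatives of $\Psi_\sigma^t$ in $(x,\eta)$ are locally bounded, uniformly in $\sigma$. We can also fix $t_0>0$ such that $\varphi_\Lambda^t$ and $\Psi_\sigma^t$ map $\supp\chi_1$ into $\ml U$ for $|t|\leq t_0$.

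Fix $A\in\ml C_c^\infty(\IR\times\omega^\perp)$ of unit $L^2$ norm. Given a scale $h\ll\delta\ll1$, set $\tau:=h/\delta$ and
$$f^0[A]:=\delta^{-\frac12}\tau^{-\frac{d-1}2}A\Big(\frac s\delta,\frac y\tau\Big)e^{i\eta_0\cdot y/h},\qquad f:=\Op(\chi_0)f^0[A],\qquad f_t:=U_\sigma(t)f.$$
The support of $f^0[A]$ shrinks to $x_0$, and $(hD-\eta_0)f^0[A]\to0$. Hence $f=f^0[A]+o(1)$, and $\Op(a)f=a(z_0)f+o(1)$ uniformly on bounded subsets of $S$. Lemma~\ref{l:egorov}, applied after inserting a cutoff in $\eta$ equal to $1$ near the trajectory, gives
\begin{equation}\label{e:loc}
\Op(a)f_t=a(x_t+\sigma t\omega,\eta_t)f_t+o(1),\qquad\text{for }a\text{ bounded in }S.
\end{equation}
We also have
\begin{equation}\label{e:thin}
\Op(b)f=\ml O(\tau)\qquad\text{if $b$ is bounded in $S$ and vanishes on }\ml Y\cap\supp\chi_1.
\end{equation}
Indeed, $b\chi_0=(\eta_0\cdot y)\,b_1$ with $b_1$ bounded in $\ml C_c^\infty$, and $(\eta_0\cdot y)f^0[A]=\ml O(\tau)$.

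Quasimodes are classically obtained by averaging wave packets in time \cite{PU,EN,ArMa}. For $g_1\in\ml C_c^\infty(\IR;\IR)$ and $\lambda\in\IR$, set
$$u[g_1]=u_{\sigma,\lambda}[g_1]:=\frac1{\sqrt{2\pi h}}\int g_1(t)e^{it\lambda/h}f_t\,dt.$$
An integration by parts and Plancherel's theorem give, for every bounded operator $B$,
\begin{equation}\label{e:planch}
(H_\sigma-\lambda)u[g_1]=-ih\,u[g_1'],\qquad\int\la u[g_1],Bu[g_1]\ra\,d\lambda=\int g_1(t)^2\la f_t,Bf_t\ra\,dt.
\end{equation}
Finally, let $\Sigma:=2\pi hL\IZ\cap[\eps^{-1},\eps^{-1}+\eps^{-1/2}]$.

\subsection{Proof of Proposition~\ref{p:some}}
Take $\delta=\sqrt h$ and any $\sigma\in\Sigma$. Consider the quadratic form
$$Q_\lambda(w):=\la w,G_\sigma^*\Op^w_\hbar(a)G_\sigma w\ra+Rh^{-2}\|(H_\sigma-\lambda)w\|^2+\eps^3\lambda^2\|w\|^2.$$
By \eqref{e:planch}, $\int\lambda^2\|u[g]\|^2d\lambda\leq2\|H_\sigma f\|^2+\ml O(h^2)=\ml O(\eps^{-2})$. Together with \eqref{e:conj}, \eqref{e:loc} and \eqref{e:planch}, this gives
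$$\int Q_\lambda(u[g])\,d\lambda=\int g(t)^2a(x_t+\sigma t\omega,\omega)\,dt+R\|g'\|^2+o(1).$$
Since $\sigma\to\infty$, the right-hand side tends to $M:=\int a\,d\mu^\Gamma+R\,c(\Gamma)^2$. Moreover, $\int\|u[g]\|^2d\lambda\to1$. There is thus a $\lambda$ for which $u[g]\neq0$ and $Q_\lambda(u[g])\leq(M+o(1))\|u[g]\|^2$. This forces $\eps^3\lambda^2=\ml O(1)$, hence $\eps^2\lambda\to0$. We take $E=\sigma^2/2+\lambda$ and $u=G_\sigma u[g]/\|u[g]\|$. \qed

\subsection{Proof of Theorem~\ref{t:most}}
We now assume that $h/\eps\to0$, and we take $\delta:=(h/\eps+\eps)^{1/3}$. Then $h\ll\delta\ll1$ and
\begin{equation}\label{e:scales}
\eps\leq\delta^3,\qquad h/\eps\leq\delta^3,\qquad\tau/\eps\leq\delta^2.
\end{equation}
Let $\IE$ denote the mean over $\sigma\in\Sigma$. For functions of $(\sigma,\lambda)$, set $\|\cdot\|_1:=\IE\int|\cdot|\,d\lambda$. The function $\ml K(r):=\la A,A(\cdot,\cdot-r\eta_0)\ra$ is smooth, compactly supported and positive definite, with $\ml K(0)=1$. Hence
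$$m(\lambda):=\frac1{2\pi}\int e^{ir\lambda}\ml K(r)\,dr\qquad\text{and}\qquad m_h(\lambda):=\frac1\delta\,m\Big(\frac{\lambda-\ml E}\delta\Big)$$
are probability densities. The heart of the proof is that, for most $(\sigma,\lambda)$, different times do not interfere in $u[g]$, even if the trajectory $(z_t)$ is periodic.

\begin{lemm}\label{l:key}
For all $g_1,g_2\in\ml C_c^\infty(\IR;\IR)$, one has $\big\|\la u[g_1],u[g_2]\ra-m_h\int g_1g_2\,dt\big\|_1\to0$.
\end{lemm}

\begin{proof}
For $F\in\ml C_c^\infty(\IR)$, set
$$\ml D_F(\sigma,\lambda):=\frac1{2\pi h}\int F(t)e^{it\lambda/h}\la f,f_t\ra\,dt.$$
Then $\la u[g_1],u[g_2]\ra=\ml D_F$ for $F=F_{g_1,g_2}:=\int g_1(t')g_2(t'+\cdot)\,dt'$. Let $\ml J$ be the space of all $F$ such that $\|\ml D_F-F(0)m_h\|_1\to0$. We will prove that $\ml J=\ml C_c^\infty(\IR)$.

For $\phi\in\ml C_c^\infty(\IR)$, we have
$$\ml D_{\phi F}(\sigma,\lambda)=\frac1{2\pi}\int\hat\phi(\theta)\,\ml D_F(\sigma,\lambda+h\theta)\,d\theta.$$
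Since $h/\delta\to0$, we also have $m_h(\cdot+h\theta)-m_h\to0$ in $L^1$ for each $\theta$. So $\ml J$ is an ideal. By a partition of unity, it suffices to find, for every $t_1\in\IR$, an $F\in\ml J$ with $F(t_1)\neq0$.

\emph{Step 1: $t_1=0$.} Write $\ml T\circ\Psi_\sigma^t-\ml T=tb$, where $b:=\int_0^1\{p_\sigma,\ml T\}\circ\Psi_\sigma^{rt}\,dr$. For $|t|\leq t_0$, the symbol $b$ is bounded in $\ml C_c^\infty$ and equals $1+\ml O(\eps)$ on $\supp\chi_1$. By \eqref{e:duhamel} applied to $\ml T\circ\Psi^t_\sigma$,
$$tf=\big(U_\sigma(-t)\Op(\ml T)U_\sigma(t)-\Op(\ml T)\big)\Op(\chi_1/b)f+\ml O(h).$$
Take the scalar product with $U_\sigma(-t)f$. By \eqref{e:thin}, both $\Op(\ml T)f$ and $\Op(\ml T)\Op(\chi_1/b)f$ are $\ml O(\tau)$. Hence
\begin{equation}\label{e:decay}
|\la f,f_t\ra|\leq C\min(1,\tau/|t|)\qquad\text{for }|t|\leq t_0.
\end{equation}
Next, \eqref{e:psigma} gives
$$(H_\sigma-\ml E)f^0[A]=\delta f^0[\eta_0\cdot D_yA]+\ml O\big(\sigma h/\delta+\delta^2+\tau+\eps\big).$$
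The remainder is $\ml O(\delta^2)$ by \eqref{e:scales}, and the same holds for the translates of $A$ by bounded vectors. By Duhamel's formula, for each fixed $r$,
$$U_\sigma(\tau r)f^0[A]=e^{-ir\ml E/\delta}f^0[A(\cdot,\cdot-r\eta_0)]+\ml O(\delta).$$
Thus $e^{ir\ml E/\delta}\la f,f_{\tau r}\ra\to\ml K(r)$.

Let $F=F_{g_1,g_1}$, with $\|g_1\|=1$ and $\supp g_1\subset[-t_0/2,t_0/2]$. Then $F(0)=1$ and
$$\delta\,\ml D_F(\sigma,\ml E+\delta\lambda)=\frac1{2\pi}\int e^{ir\lambda}F(\tau r)\,e^{ir\ml E/\delta}\la f,f_{\tau r}\ra\,dr.$$
By \eqref{e:decay}, dominated convergence and Plancherel's theorem, this function of $\lambda$ tends to $m$ in $L^2$, uniformly in $\sigma$. It is nonnegative and its integral $\|f\|^2$ tends to $1$. The convergence therefore holds in $L^1$, and $F\in\ml J$.

\emph{Step 2: $t_1\neq0$.} Take $g_1$ of unit norm, supported close to $0$, and let $g_2:=g_1(\cdot-t_1)$ and $F:=F_{g_1,g_2}$. Then $F(t_1)=1$ and $F(0)=0$, so we must show that $\|\ml D_F\|_1\to0$. For any bounded operators $\Pi=\Pi_\sigma$,
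$$\ml D_F=\la(1-\Pi^*)u[g_1],u[g_2]\ra+\la u[g_1],\Pi u[g_2]\ra.$$
The Cauchy--Schwarz inequality and \eqref{e:planch} give
\begin{equation}\label{e:separate}
\|\ml D_F\|_1^2\leq C\,\IE\int\Big(g_1(t)^2\|(1-\Pi^*)f_t\|^2+g_2(t)^2\|\Pi f_t\|^2\Big)dt.
\end{equation}
We thus look for an observable $\Pi$ that distinguishes times near $0$ from times near $t_1$.

If $\ml T(z_{t_1})=t_1$, take $\Pi=\Op(\phi\circ\ml T)$, where the real function $\phi$ equals $1$ near $0=\ml T(z_0)$ and vanishes near $t_1$. If $\supp g_1$ is small enough, the right-hand side of \eqref{e:separate} tends to $0$ by \eqref{e:loc}.

Otherwise, we may assume that $\ml T(z_t)\neq t$ on $\supp g_2$ and that $|t|\leq t_0$ on $\supp g_1$. We compare the time shown by the fast rotation along $\omega$ with the time shown by $\ml T$, through the unitary operator
$$B:=e^{-2i\pi L\sigma\Op(\ml T)}\,e^{2i\pi v\cdot(x-x_0)}.$$
Its two factors commute up to $\ml O(\sigma h)=o(1)$. Since $v\cdot x_t$ is constant, \eqref{e:loc} shows that the second factor maps $f_t$ to $e^{2i\pi L\sigma t}f_t+o(1)$. As $\sigma(h+\eps^2)\to0$, the second part of Lemma~\ref{l:egorov} gives, for each fixed $n\in\IZ$,
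\begin{equation}\label{e:clock}
B^nf_t=U_\sigma(t)\,e^{2i\pi nL\sigma R_t}f+o(1),\qquad R_t:=\Op(t-\ml T\circ\varphi_\Lambda^t).
\end{equation}
Note that neither $f$ nor the self-adjoint operator $R_t$ depends on $\sigma$.

For $|t|\leq t_0$, the symbol of $R_t$ vanishes on $\ml Y\cap\supp\chi_1$. By \eqref{e:thin} and \eqref{e:scales}, $\sigma R_tf\to0$. Hence $B^nf_t=f_t+o(1)$.

For $t\in\supp g_2$, we have $R_tf=(t-\ml T(z_t))f+o(1)$. The spectral measure of $R_t$ in the state $f$ therefore tends to a Dirac mass at a nonzero point. For $n\neq0$, summing a geometric series gives $\IE\,e^{2i\pi nL\sigma r}=\ml O(\sqrt\eps)$, locally uniformly in $r\neq0$. By \eqref{e:clock}, $\IE\la f_t,B^nf_t\ra\to0$.

Now take $\Pi:=\frac1N\sum_{n=1}^NB^n$. Then $(1-\Pi^*)f_t\to0$ on $\supp g_1$, and $\IE\|\Pi f_t\|^2\to1/N$ on $\supp g_2$. By \eqref{e:separate}, $\limsup\|\ml D_F\|_1^2\leq C/N$ for every $N$. Hence $F\in\ml J$.
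\end{proof}

We can now prove Theorem~\ref{t:most}. Let $\mathbb P$ be the product of the uniform probability on $\Sigma$ and of $m_h(\lambda)d\lambda$. Let $a\in\ml C_c^\infty(T^*\IT^d;\IR)$ satisfy $\omega\cdot\partial_xa=0$, and set $g_a(t):=g(t)a(z_t)$. By \eqref{e:loc} and Plancherel's theorem, $\IE\int\|\Op(a)u[g]-u[g_a]\|^2d\lambda\to0$. Lemma~\ref{l:key} then shows that, in $\mathbb P$-probability,
\begin{equation}\label{e:proba}
\frac{\|u[g]\|^2}{m_h}\to1,\qquad\frac{\|u[g']\|^2}{m_h}\to\|g'\|^2,\qquad\frac{\la u[g],\Op(a)u[g]\ra}{m_h}\to\int g(t)^2a(z_t)\,dt.
\end{equation}
Using a countable dense family of such $a$, we find sets $\Omega\subset\Sigma\times\IR$ with $\mathbb P(\Omega)\to1$ on which each of these limits is uniform. Define
$$J^\Gamma:=J\cap\{\sigma^2/2+\lambda:\ (\sigma,\lambda)\in\Omega\}.$$

To see that $|J^\Gamma|/|J|\to1$, we check that the law of $\sigma^2/2+\lambda$ under $\mathbb P$ is within $o(1)$, in total variation, of the uniform law on $J$. Its density is $\IE\,m_h(\cdot-\sigma^2/2)$. The gaps between consecutive points $\sigma^2/2$ all equal $(2\pi L+o(1))h/\eps=o(\delta)$. Spreading each point uniformly over the following gap therefore changes this density by $o(1)$ in $L^1$. The result is $m_h*(\mathbf 1_J/|J|)+o(1)$, which equals $\mathbf 1_J/|J|+o(1)$ in $L^1$ because $|J|\to\infty$.

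Let $E=\sigma^2/2+\lambda\in J^\Gamma$, with $(\sigma,\lambda)\in\Omega$. Set $w:=u[g]/\|u[g]\|$ and $u:=G_\sigma w$. By \eqref{e:planch} and \eqref{e:proba},
$$\|(H-E)u\|=\|(H_\sigma-\lambda)w\|=(c(\Gamma)+o(1))h.$$
It remains to identify the measure of $u$. For $b\in\ml C_c^\infty(T^*\IT^d)$, we have $\sigma\Op(\omega\cdot\partial_xb)=\frac ih[H_\sigma,\Op(b)]+\ml O(1)$, so $\la w,\Op(\omega\cdot\partial_xb)w\ra=\ml O(\eps)$. Every $a\in\ml C_c^\infty(T^*\IT^d)$ is the sum of its average along $\omega$ and of a term $\omega\cdot\partial_xb$. By \eqref{e:proba}, $\la w,\Op(a)w\ra\to\int a(x,\eta)\,d\rho^\Gamma$. In particular, $w=\chi(hD)w+o(1)$ for some compactly supported $\chi$.

Finally, let $a(x,\eta_{\Lambda'},\xi)\in\ml A$. By \eqref{e:conj}, $G_\sigma^*\hat aG_\sigma$ is, up to $\ml O(\eps)$, the quantization of
$$a\big(x,\ \eta_{\Lambda'}+\sigma\omega_{\Lambda'},\ \eps\eta+\eps\sigma\omega\big).$$
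This symbol is bounded in $S$. In $\ml C^\infty_{\rm loc}$, it tends to $a(x,\eta_{\Lambda'},\omega)$ if $\Lambda'\subset\Lambda$, and to $0$ otherwise. Hence $\la u,\hat au\ra\to\int a\,d\rho^\Gamma$. \qed

\subsection{Proof of Proposition~\ref{p:max}}
We use the notation of paragraph~\ref{ss:averaging} and the transverse coordinate $y$ near $\gamma$. It suffices to find normalized functions $w(y)$, with supports shrinking to $0$, such that
\begin{equation}\label{e:transverse}
\big(-\tfrac12h^2\Delta_y+V_\Lambda-V(\gamma)-\varsigma\big)w=o(h).
\end{equation}
Indeed, we then have $hDw=\ml O(1)$, and the last two terms of \eqref{e:psigma} contribute $\ml O(\eps)=o(h)$. So $u=G_\sigma w$ has the required properties.

Set $y=\sqrt\varsigma\,Y$ and $h':=h/\varsigma\to0$. The operator in \eqref{e:transverse} becomes $\varsigma(-\frac12h'^2\Delta_Y+V^\varsigma-1)$. In suitable orthonormal coordinates, $V^\varsigma\to-\frac12\sum\kappa_i^2Y_i^2$ in $\ml C^\infty_{\rm loc}$, with $\kappa_i\geq0$. Let $Y(t,Y')$ be the trajectory of energy $1$ that leaves $(0,Y')$ in the direction of the positive $Y_1$-axis. (If $d=2$, there is no $Y'$.) For the limit potential,
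$$Y_1(t,Y')=\Big(2+\sum_{i\geq2}\kappa_i^2Y_i'^2\Big)^{1/2}\int_0^t\cosh(\kappa_1r)\,dr,\qquad Y_i(t,Y')=Y_i'\cosh(\kappa_it)\quad(i\geq2).$$
Given $T$, this map is an embedding of $[-T,T]\times\ml B$ for some small closed ball $\ml B$ centered at $0$. The same is then true for small $\varsigma$. On the image, the method of characteristics gives a smooth solution of $\frac12|\nabla\Theta|^2+V^\varsigma=1$ with $\nabla\Theta=\partial_tY$.

Let $j$ be the Jacobian of the embedding, and let $g\in\ml C_c^\infty(-T,T)$ and $b\in\ml C_c^\infty(\mathring{\ml B})$ have unit $L^2$ norm. The WKB state $g(t)b(Y')|j|^{-1/2}e^{i\Theta/h'}$ has unit norm, and its image under $-\frac12h'^2\Delta_Y+V^\varsigma-1$ is
$$-ih'g'(t)b(Y')|j|^{-1/2}e^{i\Theta/h'}+\ml O_{g,b}(h'^2).$$
We can take $\|g'\|=\ml O(1/T)$. Letting $T\to\infty$ slowly gives \eqref{e:transverse}. \qed

\appendix

\section{Measures with finite Fisher information}\label{a:measures}

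Replacing $a$ by its multiples in \eqref{e:fisher}, we get
\begin{equation}\label{e:cs}
\Big|\int X_\Lambda a\,d\rho\Big|\leq2\sqrt{I_\Lambda(\rho)}\;\|a\|_{L^2(\rho)},\qquad a\in\ml C_c^\infty(Z_\Lambda;\IR).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:reg}]
By Theorem~\ref{t:inv}, $\nu$ is the sum of the projections of the $\rho_\Lambda$. For $\Lambda$ of rank $d-1$, let $\mathrm{Crit}_\Lambda:=\{\eta=0,\ \nabla V_\Lambda=0\}\subset Z_\Lambda$. Let $\nu_{\rm sing}$ be the sum of the projections of the restrictions of these $\rho_\Lambda$ to $\mathrm{Crit}_\Lambda$. By translation invariance, it is a superposition of measures $\delta_\gamma$ with $\gamma$ critical. Set $\nu_{\rm reg}:=\nu-\nu_{\rm sing}$.

Let $N\subset\IT^d$ be a Borel set of zero two-dimensional Hausdorff measure. If $\Lambda$ has rank at most $d-2$, translation invariance and Fubini's theorem give $\rho_\Lambda(\{x\in N\})=0$.

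Now let $\Lambda=\Lambda_v$ and $N':=\{x\in N\}\setminus\mathrm{Crit}_\Lambda$. On a nonconstant trajectory $(x_t,\eta_t)$, the zeros of $\eta_t$ are isolated. Away from these times, $(s,t)\mapsto x_t+sv$ is an immersion, so the preimage of $N$ has zero Lebesgue measure. By Fubini's theorem and translation invariance, $(\varphi_\Lambda^t)_*\rho_\Lambda(N')=0$ for almost every $t$. By \eqref{e:cs}, the map $t\mapsto(\varphi_\Lambda^t)_*\rho_\Lambda$ is Lipschitz in total variation. Hence $\rho_\Lambda(N')=0$, and $\nu_{\rm reg}(N)=0$.

The last assertion follows because $\nu_{\rm reg}(\gamma)=0$ and $\delta_{\gamma'}(\gamma)=0$ for $\gamma'\neq\gamma$.
\end{proof}

\begin{lemm}\label{l:approx}
Every $\mu\in\ml M_c(V)$ is the weak limit of a sequence of finite convex combinations $\sum_j\beta_j\mu^{\Gamma_j}$, each made of arcs with pairwise distinct energies, such that $\limsup\sum_j\beta_jc(\Gamma_j)^2\leq c^2$.
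\end{lemm}

\begin{proof}
We keep finitely many terms of \eqref{e:Mc}, carrying almost all the mass, and treat each of them separately. Write $\rho$, $I$, $X$ and $\varphi^t$ for $\rho_\Lambda$, $I_\Lambda(\rho_\Lambda)$, $X_\Lambda$ and $\varphi^t_\Lambda$.

Fix $\kappa>0$ and $g_0\in\ml C_c^\infty(\IR;\IR)$ with $\|g_0\|=1$ and $\|g_0'\|\leq\kappa$. Take finitely many nonnegative $\zeta_j\in\ml C_c^\infty(Z_\Lambda)$ with $\sum\zeta_j\leq1$, choose points $z^j\in\supp\zeta_j$, and set
$$m_j(t):=g_0(t)^2\int\zeta_j\circ\varphi^{-t}\,d\rho.$$
If $\sum\zeta_j=1$ on a large compact set and the supports of the $\zeta_j$ are small, then $\sum_j\int m_j(t)\,\delta_{\varphi^t(z^j)}\,dt$ is as close to $\rho$ as we wish in the narrow topology.

For real $b_j\in\ml C_c^\infty(\IR)$, let $a(t,z):=\sum b_j(t)\zeta_j(\varphi^{-t}z)$. Then $(\partial_t+X)a=\sum b_j'\,\zeta_j\circ\varphi^{-t}$ and $a^2\leq\sum b_j^2\,\zeta_j\circ\varphi^{-t}$. An integration by parts in $t$ and \eqref{e:cs} give
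\begin{align*}
\sum_j\int b_j'm_j\,dt&=\iint(\partial_ta+Xa)\,g_0^2\,d\rho\,dt\leq2(\kappa+\sqrt I)\Big(\iint a^2g_0^2\,d\rho\,dt\Big)^{1/2}\\
&\leq(\kappa+\sqrt I)^2+\sum_j\int b_j^2m_j\,dt.
\end{align*}
Choose $b_j=-m_j'/(2m_j+2r)$ with $r>0$. The functions $g_j:=\sqrt{m_j+r}-\sqrt r\in\ml C_c^\infty(\IR)$ then satisfy
$$\sum_j\|g_j'\|^2=\sum_j\int\frac{m_j'^2}{4(m_j+r)}\,dt\leq(\kappa+\sqrt I)^2,$$
and $g_j^2\to m_j$ as $r\to0$. So $\rho$ is approximated by $\sum_j\int g_j(t)^2\delta_{\varphi^t(z^j)}\,dt$. As $\rho$ is invariant under the translations by $\Lambda^\perp$, it is also approximated by the average of this measure over them.

It remains to replace each averaged term by an arc. Write $z^j=(x_0,\eta_0,\xi)$. Rational directions are dense in $\Lambda^\perp$. There are thus primitive vectors $v_n\in\Lambda^\perp$ with $v_n/|v_n|\to\xi$ and $k\cdot v_n\neq0$ for all $k\notin\Lambda$ with $|k|\leq n$. Then $\eta_0\perp v_n$, and $V_{\Lambda_{v_n}}\to V_\Lambda$ in $\ml C^\infty$. Moreover, the uniform measure on the circle $\IR v_n\subset\IT^d$ tends to the Haar measure of the subtorus generated by $\Lambda^\perp$. For $g_j\neq0$, the $(x,\xi)$-marginal of the $j$-th term is therefore the limit of $\|g_j\|^2\mu^{\Gamma}$, with $\Gamma=(v_n,x_0,\eta_0,g_j/\|g_j\|)$, and $\|g_j\|^2c(\Gamma)^2=\|g_j'\|^2$. An arbitrarily small change of each $\eta_0$ in $v_n^\perp$ makes these vectors nonzero and all the energies distinct. We conclude by dividing by the total mass, which is close to $1$.
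\end{proof}

\section{Background on semiclassical analysis}\label{a:calculus}

We refer to \cite[Ch.~4 and 5]{Zw} and to \cite[App.~B]{MR}. If $\hat a_k(\eta)$ denotes the $k$-th Fourier coefficient of $a$ in $x$, the Weyl quantization on $\IT^d$ is given by
$$\Op(a)e^{2i\pi k\cdot x}=\sum_{l\in\IZ^d}\hat a_{l-k}\big(\pi h(l+k)\big)e^{2i\pi l\cdot x}.$$
In particular, $\Op_\hbar^w(a)=\Op(a(x,\eps\eta))$ and $e^{-2i\pi k\cdot x}\Op(a)e^{2i\pi k\cdot x}=\Op(a(x,\eta+2\pi hk))$. The norm of $\Op(a)$ on $L^2$ is bounded by a fixed seminorm of $a$ in $S$, and $\Op(a)^*=\Op(\bar a)$. Uniformly on bounded subsets of $S$, one has
\begin{equation}\label{e:garding}
\|\Op(a)\|\leq\sup|a|+o(1),\qquad a\geq0\ \Longrightarrow\ \Op(a)\geq-Ch,
\end{equation}
and, with $\{a,b\}:=\partial_\eta a\cdot\partial_xb-\partial_xa\cdot\partial_\eta b$,
\begin{equation}\label{e:calculus}
\Op(a)\Op(b)=\Op(ab)+\ml O(h),\qquad\tfrac ih[\Op(a),\Op(b)]=\Op(\{a,b\})+\ml O(h).
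\end{equation}
Formulas \eqref{e:calculus} also hold when $a$ is a polynomial in $\eta$ with coefficients bounded in $\ml C^\infty(\IT^d)$ and $b$ is bounded in $\ml C_c^\infty$. The second one is exact, for every $b\in S$, when $a$ is a polynomial in $\eta$ of degree at most two with constant coefficients. Finally, in \eqref{e:conj} and \eqref{e:clock} we used the elementary bounds $\|[B,e^{iA}]\|\leq\|[B,A]\|$ and $\|e^{iA}-e^{iA'}\|\leq\|A-A'\|$, valid for bounded operators with $A$ and $A'$ self-adjoint.

\end{document}
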